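\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\ind}{\mathbf 1}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\fn}{\mathfrak n}
\newcommand{\go}{\omega}
\newcommand{\gep}{\varepsilon}

\title[Sharpness for self-avoiding walk on a percolation cluster]
{Sharpness of the averaging transition for the self-avoiding walk on the infinite percolation cluster in dimension five and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

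\begin{document}

\begin{abstract}
For supercritical Bernoulli percolation on $\bbZ^d$, let $Z_N$ count the open self-avoiding paths of length $N$ from the origin. Let $p_c^{(2)}$ be the threshold above which the quenched and annealed connective constants coincide. We prove that this threshold is sharp for all $d\ge5$. For every $p>p_c^{(2)}$, the ratio $Z_N/\bbE[Z_N]$ converges in $L^1$ to a limit which is positive on the infinite cluster. The uniform open path then has the same Brownian scaling limit as without dilution, and two independent samples share a tight number of edges. Below $p_c^{(2)}$ the ratio decays exponentially, so there is no intermediate phase. We also show that $p_c^{(2)}<1$.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{L1,L2}, Lacoin proposed to study the self-avoiding walk on a supercritical percolation cluster by comparing the growth rate of the number $Z_N$ of open paths with that of its mean. He proved that the two rates differ in dimension two, and that they differ near the percolation threshold when the dimension is large. Behind this programme is a heuristic principle: when the rates agree, the disorder should average out, and the walk should behave as it does on $\bbZ^d$. Le Doussal and Machta \cite{LDM} predicted such an averaging phase above four dimensions.

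Equality of growth rates is, however, very weak information. It allows $Z_N/\bbE[Z_N]$ to vanish subexponentially, and by itself it says nothing about trajectories. The purpose of this paper is to prove the principle in every dimension $d\ge5$, for all values of the percolation parameter except possibly one.

\medskip

The closest earlier results concern directed polymers. There, Comets and Yoshida \cite{CY} proved diffusivity whenever the normalized partition function has a positive limit. The absence of an intermediate phase of subexponential decay was conjectured in \cite{CH,CY} and proved by Junk and Lacoin \cite{JL}. These proofs rely on the Markov property of the walk and on the martingale property of the partition function. The self-avoiding walk has neither, and we take a different route. For this model, the earlier rigorous work that we know of \cite{L1,L2,CS} deals with growth rates and critical points.

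\subsection{Model and results}

Let $\cS_N$ be the set of nearest-neighbor self-avoiding paths of length $N$ from the origin of $\bbZ^d$. Let $\pi_N$ be the uniform law on $\cS_N$, and $\mu=\lim|\cS_N|^{1/N}$. Under $\bbP=\bbP_p$ the edges are open independently with probability $p$, and $\go$ is the set of open edges. We identify a path with its set of edges and put
\[
Z_N:=|\{S\in\cS_N: S\subset\go\}|,\qquad W_N:=\frac{Z_N}{\bbE[Z_N]}=\frac{Z_N}{p^N|\cS_N|}.
\]
For $p>p_c$, let $\cC$ be the infinite cluster. On $\{0\in\cC\}$, let $\pi_N^\go$ be the uniform law on the open paths of $\cS_N$.

By \cite[Proposition 1.1]{L1}, $\limsup Z_N^{1/N}$ is a.s.\ equal on $\{0\in\cC\}$ to a constant $\mu_d(p)\le p\mu$, and $\mu_d(p)/p$ is non-decreasing. Hence there is $p_c^{(2)}\in[p_c,1]$ such that
\[
\mu_d(p)<p\mu\ \text{ for } p_c<p<p_c^{(2)},\qquad \mu_d(p)=p\mu\ \text{ for }p>p_c^{(2)}.
\]

Let $S^{(N)}\in C([0,1],\mathbb R^d)$ be the linear interpolation of $k/N\mapsto S_k/\sqrt N$. For $d\ge5$, Hara and Slade \cite{HS} proved that under $\pi_N$ it converges in law to a non-degenerate Brownian motion $B$. We write $\Lambda_R:=[-R,R]^d\cap\bbZ^d$. Our main result is the following.

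\begin{theorem}\label{main}
Let $d\ge5$ and $p>p_c^{(2)}$.
\begin{itemize}
\item[(i)] $W_N$ converges in $L^1(\bbP_p)$ to a limit $W_\infty$, and $W_\infty>0$ a.s.\ on $\{0\in\cC\}$.
\item[(ii)] For every bounded continuous $F$ on $C([0,1],\mathbb R^d)$,
\[
\pi_N^\go\big[F(S^{(N)})\big]\longrightarrow \mathrm E[F(B)]\quad\text{in $\bbP_p(\,\cdot\mid 0\in\cC)$-probability.}
\]
\item[(iii)] Two replicas share edges only near their starting point:
\[
\lim_{R\to\infty}\limsup_{N\to\infty}\bbE_p\Big[(\pi_N^\go)^{\otimes2}\big(S,S'\text{ share an edge not in }\Lambda_R\big)\,\Big|\,0\in\cC\Big]=0.
\]
\end{itemize}
\end{theorem}

Thus for $p\neq p_c^{(2)}$ there are only two possibilities. Either $W_N$ decays exponentially, or (i)--(iii) hold and the exponents take their undiluted values $\gamma=1$ and $\nu=1/2$. The theorem makes no smallness assumption on the dilution. To show that it is not vacuous, we give a separate perturbative argument.

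\begin{proposition}\label{nonempty}
For every $d\ge5$, $p_c^{(2)}<1$.
\end{proposition}

Together with \cite{L2}, this shows that for large $d$ both phases occur inside $(p_c,1)$. We do not determine what happens at $p=p_c^{(2)}$. For directed polymers the critical point belongs to the averaging phase \cite{JL}, and we expect the same here.

\subsection{Ideas behind the proof and interpretation of the result}

As in \cite{LPP,Bi,L2}, $W_N$ is the density of the law of an environment in which a random path, the \emph{spine}, has been opened. Uniform integrability of $W_N$ means that the spine cannot be detected with near certainty; see \cite{BP} for this point of view. Assume that $\mu_d(p_0)=p_0\mu$, and let $p>p_0$. The proof has three steps.

First, take a spine of length $n$, trim its ends, and move its starting point at random within distance $\sqrt n$. At parameter $p_0$, its likelihood ratio is typically at most $n^{o(1)}$. Otherwise a long spine would create a chain of rare favorable boxes, and $W_N$ would decay exponentially. This step borrows from the coarse graining of \cite{L1}, and from the use of rare favorable regions in \cite{JL}.

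Second, the passage from $p_0$ to $p$ turns this weak bound into a strong one: the shifted spine becomes invisible, up to a polynomially small error. The reason is that a bound on the likelihood ratio at $p_0$ controls the overlap of two replicas at $p$. A link of this kind is known for Gaussian chaos \cite{Sh}.

Third, a true spine is not randomly shifted, but we can cut short gaps in it at random times. This has almost no effect on the best test, because the overlap is small. Once the gaps are there, each piece between two gaps is randomly shifted relative to all the others. We can therefore erase the pieces one at a time, until only a bounded number of edges remain.

\section{Decomposing the proof of Theorem \ref{main}}

From now on $d\ge5$. We write $|x|$ for the supremum norm and $S[a,b]$ for the part of $S$ between times $a$ and $b$. We set
\[
g(x):=(1\vee|x|)^{2-d},\qquad q_n(x):=\pi_n(S_n=x),
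\]
and we give a path $\gamma$ of length $n$ the weight $w(\gamma):=\mu^{-n}$. The constants $c,C$ may depend on $d$, on the percolation parameters and on fixed exponents.

\subsection{The homogeneous walk}

We use the convergence of $S^{(N)}$ to $B$ and the following known facts.

\begin{itemize}
\item[(A1)] $|\cS_n|/\mu^n$ has a positive finite limit \cite{HS}. In particular $\mu^n\le|\cS_n|\le K\mu^n$ for some $K$.
\item[(A2)] For all $n\ge1$, the total weight of the self-avoiding paths from $0$ to $x$ of length at most $n$ is at most $Cg(x)e^{-c|x|/\sqrt n}$. This is the bound $G_z(x)\le Cg(x)e^{-c\,m(z)|x|}$ of Liu \cite[Theorem 1.3]{Liu} on the two-point function. We take $z=e^{-1/n}/\mu$ and use $m(z)\sim c(\mu^{-1}-z)^{1/2}$ from \cite{HS}.
\item[(A3)] The law of $S[0,k]$ under $\pi_N$ converges for each $k$, which defines a law $\pi_\infty$ on infinite paths \cite{La,HS}. Two samples of $\pi_\infty$, conditioned on any two initial segments of length $k$ and of positive probability, can be coupled so that their increments eventually agree \cite[Section 4]{Ma}.
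\end{itemize}
The coupling in (A3) is needed only for Theorem \ref{main}(ii).

By (A1), if a walk with law $\pi_N$ is cut at deterministic times into $j$ pieces, the joint law of the pieces, translated to the origin, is at most $K^j$ times the product of the uniform laws. We call this \emph{cutting}.

\begin{lemma}\label{hom}
\begin{itemize}
\item[(a)] $\pi_n(\max_i|S_i|\ge R)\le Cne^{-cR/\sqrt n}$.
\item[(b)] For every $\gep>0$, $\max_x q_n(x)\le C_\gep n^{-d/2+\gep}$.
\item[(c)] Let $S\sim\pi_n$, $S'\sim\pi_{n'}$ and $Y\sim q_m$ be independent. Uniformly in $n,n',x$,
\begin{gather*}
\bP(\exists i>m: S_i=x)\le C/m,\\
\bP(\exists i,j:\ i+j>m,\ S_i=S'_j)+\bP(S\text{ meets }x+Y+S')\le Cm^{-1/4}.
\end{gather*}
\item[(d)] For fixed $k$, $S[0,k]$ and $S^{(N)}$ are asymptotically independent under $\pi_N$.
\end{itemize}
\end{lemma}

\begin{proof}
By (A1) and (A2), $S$ visits $x$ with probability at most $Cg(x)e^{-c|x|/\sqrt n}$. Summing over $|x|\ge R$ gives (a).

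For (b), given $\phi\ge0$ on $\bbZ^d$, let $M_R\phi(x):=\max_{x+\Lambda_R}\phi$ and $\|\phi\|_R:=\sum_xM_R\phi(x)$. Let $U_R$ be the uniform law on $\Lambda_R$. From $\psi\le U_r*M_r\psi$ we get $\|\phi*\psi\|_R\le\|\phi*U_r\|_R\|\psi\|_r$. Fix an integer $k\ge2$ and set $m=\lfloor n/k\rfloor$. Cutting gives
\[
\|q_n\|_{\sqrt n}\le K^2\,\|q_{n-m}*U_{\sqrt m}\|_{\sqrt n}\,\|q_m\|_{\sqrt m}.
\]
By the invariance principle, $n^{d/2}q_{n-m}*U_{\sqrt m}(\sqrt n\,\cdot)$ converges uniformly to a Gaussian density averaged over a cube. The sites outside $\Lambda_{R\sqrt n}$ contribute at most $Ck^{d/2}\pi_{n-m}(|S_{n-m}|\ge(R-2)\sqrt n)$ to the middle norm. Letting $n$ and then $R$ tend to infinity, we see that the upper limit of this norm is bounded independently of $k$. Iterating, $\|q_n\|_{\sqrt n}\le C_kn^{C/\log k}$. Since $\|q_n\|_{\sqrt n}\ge|\Lambda_{\sqrt n}|\max q_n$, (b) follows by taking $k$ large.

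Cutting and (b) give $\bP(S_i=x)\le Ci^{-2}$, hence the first bound in (c). The other two probabilities are at most $C\sum_y\min(1/m,g(y))g(y)$ and $C\sum_yq_m(y)\,g*g(x+y)$. We use $g*g(y)\le C(1\vee|y|)^{4-d}$ and $q_m\le Cm^{-2}$, and split the sums at distance $m^{1/4}$ from $0$ and $-x$ respectively.

For (d), take $m>k$ and let $\pi^*$ be uniform on the $N$-step paths for which $S[0,2m]$ and $S[m,N]$ are both self-avoiding. By (A1) and (c), $\pi^*$ is within $Cm^{-1/4}$ of $\pi_N$ in total variation. Under $\pi^*$, $S[0,m]$ and the increments after time $2m$ are independent given the increments in $[m,2m]$. Consider the total variation distance between the joint law of $S[0,k]$ and the increments after time $m$, and the product of their laws. Under $\pi^*$ it is therefore unchanged if we keep only the increments in $[m,2m]$. By (A3), it tends to $0$ as $N\to\infty$ and then $m\to\infty$.
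\end{proof}

\subsection{The size biasing and general spines}

Let $\Sigma$ be a random finite set of edges, independent of $\go$, with finitely supported law $\lambda$. We write $\bE$ for the joint expectation, and define
\[
W_\lambda(\go):=\sum_\sigma\lambda(\sigma)p^{-|\sigma|}\ind_{\{\sigma\subset\go\}},\qquad D_p(\lambda,u):=\bbE_p\big[(W_\lambda-u)_+\big].
\]
We also denote these by $W_\Sigma$ and $D_p(\Sigma,u)$. The spine identity $\bbE[W_\Sigma f]=\bE f(\go\cup\Sigma)$ gives
\begin{equation}\label{var}
D_p(\Sigma,u)=\max_{0\le f\le1}\big\{\bE f(\go\cup\Sigma)-u\bbE f\big\}.
\end{equation}
The maximum is attained at the increasing function $\ind_{\{W_\Sigma>u\}}$. If $\lambda\le H\lambda'+\lambda''$, where $\lambda''$ is a measure of mass $|\lambda''|$, then
\begin{equation}\label{dom}
D_p(\lambda,Hu)\le HD_p(\lambda',u)+|\lambda''|.
\end{equation}

\begin{lemma}\label{comp}
Suppose that $\Sigma$ and $\Sigma'$ are coupled so that $\Sigma'\subset(x+\Sigma)\cup\Gamma$ for some random pair $(x,\Gamma)$. Suppose that this pair takes at most $H$ values, and that $|\Gamma|\le r$. Then
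\[
D_p(\Sigma',Hp^{-r}u)\le D_p(\Sigma,u).
\]
In particular $D_p(\Sigma',u)\le D_p(\Sigma,u)$ if $\Sigma'\subset\Sigma$.
\end{lemma}

\begin{proof}
Let $A$ be an increasing event. Let $A^*$ be the union, over the possible pairs, of the events $\{(x+\go)\cup\Gamma\in A\}$. Then $\bbP(A^*)\le Hp^{-r}\bbP(A)$. By translation invariance, $\bP(\go\cup\Sigma'\in A)\le\bP(\go\cup\Sigma\in A^*)$. We conclude with \eqref{var}.
\end{proof}

\subsection{Two replicas}

When $W_\lambda(\go)>0$, let $\lambda^\go(\sigma):=\lambda(\sigma)p^{-|\sigma|}\ind_{\{\sigma\subset\go\}}/W_\lambda(\go)$. Under $\bQ=\bQ_{p,\lambda}$, let $\go$ have law $W_\lambda\,\mathrm d\bbP_p$. Given $\go$, let $\Sigma,\Sigma'$ be independent with law $\lambda^\go$. The pair $(\go,\Sigma)$ then has the law of $(\go\cup\Sigma,\Sigma)$ under $\bbP_p\otimes\lambda$. We set $I:=|\Sigma\cap\Sigma'|$.

\begin{lemma}\label{rep}
Let $0<p'<p$, $\varrho:=p'/p$ and $\Delta(u):=D_{p'}(\lambda,u)+1/u$. For all $k>0$ and $u,u_1,u_2\ge2$:
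\begin{itemize}
\item[(a)] $\bQ[\min(1,I/k)]\le8\Delta(u)+Ck^{-1}\log u$, where $C$ depends only on $\varrho$.
\item[(b)] $\bQ(I\ge k)\le\Delta(u_1)+u_1^2\Delta(u_2)+2u_1u_2\varrho^{k/2}$.
\item[(c)] For every set $\mathcal P$ of pairs, $\bQ((\Sigma,\Sigma')\in\mathcal P)\le\bQ(I\ge k)+2\sqrt{p^{-k}\lambda^{\otimes2}(\mathcal P)}$.
\item[(d)] If $\cF$ is generated by the states of a set $E$ of edges, possibly empty, then
\[
\bbE_p\big|W_\lambda-\bbE_p[W_\lambda\mid\cF]\big|\le2\sqrt{\bQ(\Sigma\cap\Sigma'\not\subset E)}.
\]
\end{itemize}
Moreover $D_p(\lambda,u)\le D_{p'}(\lambda,u)$.
\end{lemma}

\begin{proof}
Write $W=W_\lambda$. Let $\zeta\sim\bbP_\varrho$ be independent of $\go$, so that $\go\cap\zeta\sim\bbP_{p'}$. The likelihood ratio at parameter $p'$ factorizes as $W'(\go\cap\zeta)=W(\go)V(\zeta)$. Here $V$ is the likelihood ratio of $\kappa:=\lambda^\go$ at parameter $\varrho$. Thus $W$ is the conditional expectation of $W'$ given $\go$, and the last claim is Jensen's inequality. Also,
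\begin{equation}\label{post}
\bQ\big[D_\varrho(\kappa,u^2)\big]=\bbE\big[(W'-u^2W)_+\big]\le D_{p'}(\lambda,u)+\bbE[W';W<1/u]\le\Delta(u).
\end{equation}
For (a) and (b) we first fix $\go$, and then average using \eqref{post}.

\smallskip
(a) Let $v=u^2$. Call $\sigma$ good if $\bbP_\varrho(V(\zeta\cup\sigma)\le2v)\ge1/2$. The other sets have $\kappa$-mass at most $2\bbE_\varrho[V;V>2v]\le4D_\varrho(\kappa,v)$. Put
\[
m_e:=\kappa(\Sigma\text{ good},\,e\in\Sigma),\qquad s^2:=\sum_em_e^2,\qquad T(\zeta):=\sum_em_e(\ind_{\{e\in\zeta\}}-\varrho).
\]
Then $s^2=\kappa^{\otimes2}[I;\Sigma,\Sigma'\text{ good}]$. The variable $T(\zeta\cup\sigma)$ is the sum of $(1-\varrho)\sum_{e\in\sigma}m_e$ and of a term with $L^2$ norm at most $s$. Hence
\[
\tfrac{1-\varrho}2s^2-s\le\sum_{\sigma\text{ good}}\kappa(\sigma)\,\bbE_\varrho\big[T(\zeta\cup\sigma);V(\zeta\cup\sigma)\le2v\big]\le\bbE_\varrho[T_+V;V\le2v].
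\]
The right side is at most $s\sqrt{\log v}+2v\,\bbE_\varrho[(T-s\sqrt{\log v})_+]$. By Hoeffding's inequality this is at most $Cs\sqrt{\log v}$. So $s^2\le C\log v$, and (a) follows.

\smallskip
(b) Let $\xi=\zeta\cup\Sigma\cup\Sigma'$, with $(\Sigma,\Sigma')\sim\kappa^{\otimes2}$ independent of $\zeta$. Since $|\Sigma\cup\Sigma'|=|\Sigma|+|\Sigma'|-I$, we have for every $v>0$
\[
\bP(I\ge k,\,V(\xi)\le v)\le\varrho^k\,\bbE_\varrho[V^2;V\le v]\le\varrho^kv.
\]
Applying \eqref{var} once for each of the two spines, and then Markov's inequality,
\[
\bP(V(\xi)>v)\le D_\varrho(\kappa,u_1^2)+u_1^2\big(D_\varrho(\kappa,u_2^2)+u_2^2/v\big).
\]
We take $v=u_1u_2\varrho^{-k/2}$.

\smallskip
(c) For $t>0$ we have $\bQ(W<t)\le t$, and
\[
\bQ(\mathcal P,\,I<k,\,W\ge t)\le t^{-1}\lambda^{\otimes2}[p^{-I};\mathcal P,\,I<k].
\]
We optimize over $t$.

\smallskip
(d) Suppose first that $E=\emptyset$. Expand $W^2$ as a sum over pairs. As $W$ is increasing, the disjoint pairs contribute to $\bbE[W^2/(1+W)]$ at most
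\[
\bE\frac1{1+W(\go\cup\Sigma\cup\Sigma')}\le\bE\frac1{1+W(\go\cup\Sigma)}=\bbE\frac W{1+W}.
\]
The other pairs contribute at most $\bQ(I>0)$. Since $\bbE W=1$, this gives
\[
\frac12\bbE\frac{(W-1)^2}{1+W}=\bbE\frac{W^2-W}{1+W}\le\bQ(I>0),
\]
and we conclude by Cauchy--Schwarz. For general $E$, conditionally on $\cF$, the ratio $W/\bbE[W\mid\cF]$ is the likelihood ratio of $\Sigma\setminus E$ under a tilted law. We apply the previous case to this law and use Jensen's inequality under $\bQ$.
\end{proof}

\subsection{Uniform integrability}

The heart of the paper is the following statement.

\begin{proposition}\label{UI}
If $p_0>p_c$ and $\mu_d(p_0)=p_0\mu$, then $(W_N)$ is uniformly integrable under $\bbP_p$ for every $p>p_0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main} from Proposition \ref{UI}]
Choose $p'\in(p_c^{(2)},p)$. Then $(W_N)$ is uniformly integrable under $\bbP_{p'}$. We may assume that $1\le F\le2$. Set
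\[
W_N^F:=\pi_N\big[F(S^{(N)})p^{-N}\ind_{\{S\subset\go\}}\big],
\]
and let $\lambda_N\le2\pi_N$ be the law proportional to $F\pi_N$. By \eqref{dom}, $\sup_ND_{p'}(\lambda_N,u)\to0$ as $u\to\infty$. Choosing $u_1$, then $u_2$, then $k$ in Lemma \ref{rep}(b), we see that $I$ is tight under $\bQ_{p,\lambda_N}$.

Two independent samples of $\lambda_N$ meet outside $\Lambda_R$ with probability at most $C\sum_{|x|>R}g(x)^2$. So Lemma \ref{rep}(c) gives
\begin{equation}\label{far}
\lim_{R\to\infty}\sup_N\bQ_{p,\lambda_N}(S,S'\text{ share an edge not in }\Lambda_R)=0.
\end{equation}
Let $\cF_R$ be generated by the edges in $\Lambda_R$. By Lemma \ref{rep}(d), $W_N^F-\bbE[W_N^F\mid\cF_R]\to0$ in $L^1$ as $R\to\infty$, uniformly in $N$.

For fixed $R$, the walk visits $\Lambda_R$ after time $k$ with probability at most $C_R/k$. Hence (A3) and Lemma \ref{hom}(d) give
\[
\lim_{N\to\infty}\bbE[W_N^F\mid\cF_R]=\mathrm E[F(B)]\,M_R,\qquad M_R:=\pi_\infty\Big[\prod_{e\in S,\ e\subset\Lambda_R}p^{-1}\ind_{\{e\in\go\}}\Big].
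\]
Taking $F=1$, we see that $W_N$ and $M_R$ converge in $L^1$ to a common limit $W_\infty$. For general $F$ we obtain $W_N^F\to\mathrm E[F(B)]W_\infty$ in $L^1$. Statements (ii) and (iii) follow from this and \eqref{far}, once we know that $W_\infty>0$ on $\{0\in\cC\}$.

For this we adapt the decomposition used in \cite[Section 2]{L1}. Let $Z_{N,x}$ and $W_{\infty,x}$ refer to paths from $x$. If the edge $xy$ is open, then
\[
Z_{N,x}\le Z_{N+1,y}+\sum_{i\le m}(2d)^iZ_{N-i,y}+Z'_N,
\]
where $Z'_N$ counts the open paths from $x$ that visit $y$ after time $m$. By Lemma \ref{hom}(c), $\bbE Z'_N\le Cm^{-1}\bbE Z_N$. Fatou's lemma gives
\[
\bbE[W_{\infty,x};\,xy\in\go,\,W_{\infty,y}=0]\le C/m\quad\text{for every }m.
\]
So positivity propagates along open edges. Since $\bbE W_\infty=1$, ergodicity provides a.s.\ a site $x$ with $W_{\infty,x}>0$. Such a site belongs to $\cC$, and hence $W_{\infty,y}>0$ for all $y\in\cC$.
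\end{proof}

\section{Strategy of proof for Proposition \ref{UI}}

In Sections 3 to 5 we fix $p>p_0>p_c$ with $\mu_d(p_0)=p_0\mu$, and we set $b:=1/(25d)$.

\subsection{Shifted spines and blocks}

For $\gep\in(0,1/2]$, let $\nu_{n,\gep}$ be the law of $X+S[r,n-r]$. Here $r=\lceil n^\gep\rceil$, $S\sim\pi_n$, and $X$ is independent and uniform on $\Lambda_{\sqrt n}$. The first proposition is the only place where the hypothesis on $\mu_d(p_0)$ enters.

\begin{proposition}\label{smear}
For every $\gep\in(0,1/2]$ and all large $n$, $D_{p_0}(\nu_{n,\gep},n^\gep)\le n^{-b\gep}$.
\end{proposition}

The second says that, at parameter $p$, the central part of a block of the spine is invisible even if everything outside the block is known.

\begin{proposition}\label{block}
There is $\delta\in(0,1/2)$ such that the following holds for all large $n$, with $M=\lceil n^{1-\delta}\rceil$. Let $a\ge0$, $N\ge a+n$ and $S\sim\pi_N$. Let $\Gamma$ be a set of edges determined by $(S[0,a],S[a+n,N])$. Then for every increasing $f$ with values in $[0,1]$,
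\[
\bE_pf\big(\go\cup\Gamma\cup S[a+2M,a+n-2M]\big)\le\bE_pf(\go\cup\Gamma)+Cn^{-\delta/2}.
\]
\end{proposition}

These are proved in Sections 4 and 5. In the rest of this section we deduce Proposition \ref{UI} from them.

\subsection{Erasing the bulk of the spine}

Let $\lambda_{N,n}$ be the law of $S[0,n]$ under $\pi_N$, and set $h(n):=\lceil n^{1/(2d)}\rceil$.

\begin{lemma}\label{bulk}
There is $\eta>0$ such that the following holds for all large $n$, all $N\ge n$ and all $u>0$. With $S\sim\pi_N$, $h=h(n)$ and $f=\min(1,W_{\lambda_{N,n}}/u)$,
\[
\bE_pf(\go\cup S[0,n])\le\bE_pf\big(\go\cup(S[0,n]\setminus S[h,N-h])\big)+Cn^{-\eta}.
\]
\end{lemma}

\begin{proof}
Write $\lambda=\lambda_{N,n}$ and $\Sigma=S[0,n]$. We begin with a rough bound on the overlap. Let $\gep=\delta/(4d)$. A path of length $n$ is obtained from the spine defining $\nu_{n,\gep}$ by a translation and the addition of $2\lceil n^\gep\rceil$ edges of $\Lambda_n$. Moreover $\lambda\le K^2\pi_n$. By Proposition \ref{smear}, Lemma \ref{comp} and \eqref{dom},
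\[
D_{p_0}\big(\lambda,\exp(Cn^\gep\log n)\big)\le K^2n^{-b\gep}.
\]
Lemma \ref{rep}(a), with $p'=p_0$, then gives
\begin{equation}\label{rough}
\bQ_{p,\lambda}\big[\min(1,h^{-\delta}I)\big]\le Cn^{-b\gep}+Ch^{-\delta}n^\gep\log n\le Cn^{-b\gep}.
\end{equation}

Next we choose random blocks. Let $U$ be uniform on $[1/2,1]$ and independent of everything else. For each $i\ge0$ with $2^ih\le N/3$, mark the times $t_i:=\lfloor U2^ih\rfloor$ and $N-t_i$. The marks divide $[t_0,N-t_0]\supset[h,N-h]$ into blocks. The blocks adjacent to $t_i$ or $N-t_i$ have length between $2^ih/5$ and $6\cdot2^ih$.

The \emph{margins} of a block of length $m$ are its first and last $2\lceil m^{1-\delta}\rceil$ steps, and the remainder is its \emph{central part}. A given step lies in a margin with probability at most $C\sum_i(2^ih)^{-\delta}\le Ch^{-\delta}$.

Let $G$ be the set of edges of $\Sigma$ that lie in margins. Put $\xi=\go\cup\Sigma$ and $\xi'=\go\cup(\Sigma\setminus G)$. A path which is open in $\xi$ and avoids $G$ is open in $\xi'$, so
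\[
W_\lambda(\xi')\ge W_\lambda(\xi)\,\lambda^\xi(\Sigma'\cap G=\emptyset).
\]
Since $\min(1,st)\ge s\min(1,t)$ for $s\in[0,1]$, we obtain $f(\xi')\ge f(\xi)-\lambda^\xi(\Sigma'\cap G\ne\emptyset)$. The triple $(\xi,\Sigma,\Sigma')$ has law $\bQ$ and is independent of $U$. Averaging over $U$ first and using \eqref{rough},
\[
\bE f(\xi)-\bE f(\xi')\le C\,\bQ[\min(1,h^{-\delta}I)]\le Cn^{-b\gep}.
\]

Now fix $U$. The set $\Sigma\setminus G$ is contained in the union of $S[0,n]\setminus S[t_0,N-t_0]$ and of all the central parts. As $f$ is increasing, we may replace it by this union. We then remove the central parts one at a time by Proposition \ref{block}. The total cost is at most $C\sum_i(2^ih)^{-\delta/2}\le Ch^{-\delta/2}$.
\end{proof}

\subsection{Proof of Proposition \ref{UI} from Propositions \ref{smear} and \ref{block}}

We work at parameter $p$ with a smoothed version of \eqref{var},
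\[
\Psi_u(\lambda):=\max_{0\le f\le1}\Big\{\bbE[W_\lambda f]-\frac u2\bbE[f^2]\Big\}.
\]
The maximum is attained at $f=\min(1,W_\lambda/u)$, and
\[
D_p(\lambda,u)\le\Psi_u(\lambda)\le\bbE[W_\lambda^2]/u.
\]

If $n\le N/2$, then $S[0,n]\setminus S[h,N-h]=S[0,h]$. So for large $n$, Lemma \ref{bulk} gives
\[
\Psi_u(\lambda_{N,n})\le\Psi_u(\lambda_{N,h(n)})+Cn^{-\eta}.
\]
We iterate until the length falls below a large threshold $n_1$. This yields $\Psi_u(\lambda_{N,n})\le p^{-n_1}/u+Cn_1^{-\eta}$, and therefore
\begin{equation}\label{half}
\psi(u):=\sup_{n\le N/2}\Psi_u(\lambda_{N,n})\longrightarrow0\quad\text{as }u\to\infty.
\end{equation}

For $n=N$ and $h=h(N)$, Lemma \ref{bulk} leaves us with $S[0,h]\cup S[N-h,N]$. We show that the terminal piece is invisible given the initial one.

Fix $t>0$. Given $S[0,h]$, the rest of the path has law $\pi_{N-h}$ conditioned on an avoidance event. By (A1), this event has probability at least $t$, except for a set of initial segments of $\pi_N$-measure at most $K^2t$. Fix an initial segment outside this set, and let $W$ be the likelihood ratio of the conditional law of $S[N-h,N]$. Write $W=\sum_yW^{y}$ according to the value $y$ of $S_{N-2h}$. By cutting,
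\[
W^y\le a_yV_y,\qquad a_y:=K^2t^{-1}q_{N-3h}(y-S_h),
\]
where $V_y$ is the likelihood ratio of $y+S'[h,2h]$ with $S'\sim\pi_{2h}$.

By time reversal, $S'[h,2h]$ is a translate, by a vector of $\Lambda_{2h}$, of a set with law $\lambda_{2h,h}$. With $v=h^{d+1}$, Lemma \ref{comp} and \eqref{half} give
\[
\sum_y\bbE\big[(W^y-a_yv)_+\big]\le K^2t^{-1}\,\psi\big(v/|\Lambda_{2h}|\big)\longrightarrow0.
\]
Moreover $W^y$ depends only on the edges in $y+\Lambda_{2h}$, and $\sum_y\bbE W^y=1$. By Lemma \ref{hom}(b),
\[
\operatorname{Var}\Big(\sum_y\min(W^y,a_yv)\Big)\le|\Lambda_{4h}|\,v\max_ya_y\le Ct^{-1}h^{2d+1}N^{-2}\longrightarrow0.
\]
Thus $\bbE|W-1|\to0$, uniformly over the retained initial segments. Removing the terminal piece therefore changes $\bE f$ by at most $K^2t+o(1)$. As $t$ is arbitrary, $\limsup_N\Psi_u(\pi_N)\le\psi(u)$. Each $W_N$ is bounded, so \eqref{half} implies uniform integrability. \qed

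\section{Proof of Proposition \ref{smear}}

We first need a quantitative pattern theorem, in the spirit of Kesten's \cite{K}, which allows the pattern to be long and rare. Let $\cG\subset\cS_n$ and $r\le n/3$. A \emph{motif} is a translate of $\gamma[r,n-r]$ for some $\gamma\in\cG$.

\begin{lemma}\label{pattern}
For all integers $1\le s\le r$ and $L\ge1$,
\[
\pi_n(\cG)\,\pi_L(S\text{ has no motif as a subpath})\le C\big(s^{-1/4}+ns^5/L\big).
\]
\end{lemma}

\begin{proof}
Take $S\sim\pi_L$, $\gamma\sim\pi_n$ and $t$ uniform in $\{0,\dots,L\}$, all independent. Concatenate $S[0,t]$, $\gamma$ and $S[t,L]$. Call the insertion \emph{clean} if any two visits of the resulting path to the same site are at most $s$ steps apart. By cutting and Lemma \ref{hom}(c), this fails with probability at most $Cs^{-1/4}$.

Suppose that the insertion is clean, that $\gamma\in\cG$, and that $S$ has no motif. The first and third pieces are then disjoint. Erase the loop that starts when the first piece first meets the second. Erase also the loop that ends when the third piece last meets the second. We obtain a self-avoiding path $T$, of length between $L+n-2s$ and $L+n$, which contains a motif.

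Every motif of $T$ uses a step of the middle piece. So the position of the first motif of $T$ determines $t$ up to $3n+1$ choices. The triple $(S,\gamma,t)$ is determined by $T$, $t$ and the four erased self-avoiding pieces, each of length at most $s$. The product $w(S)w(\gamma)$ equals the product of the weights of $T$ and of these pieces. By (A1), the triples under consideration thus have total probability at most
\[
(L+1)^{-1}(3n+1)\,K(2s+1)\,\big(K(s+1)\big)^4.\qedhere
\]
\end{proof}

We now work at parameter $p_0$. Put
\[
\theta:=b\gep,\qquad r:=\lceil n^\gep\rceil,\qquad\ell:=\lceil n^{1/2+23\theta}\rceil,\qquad\alpha:=n^{-\theta}/8.
\]
Assume that $D_{p_0}(\nu_{n,\gep},n^\gep)>n^{-\theta}$ for some large $n$. We will show that $W_N$ decays exponentially, which contradicts $\mu_d(p_0)=p_0\mu$.

\subsection{Favorable boxes}

Let $\bar W$ be the contribution to $W_{\nu_{n,\gep}}$ of the paths $S\subset\Lambda_\ell$, and let $A:=\{\bar W>n^\gep\}$. This event is increasing, it depends only on the edges in $\Lambda_{2\ell}$, and $\bbP(A)\le n^{-\gep}$. By our assumption and Lemma \ref{hom}(a), $\bbE[\bar W;A]\ge4\alpha$. Hence the set
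\[
\cG:=\big\{\gamma\in\cS_n:\ \gamma\subset\Lambda_\ell,\ \bP\big(\go\cup(X+\gamma[r,n-r])\in A\big)\ge2\alpha\big\}
\]
satisfies $\pi_n(\cG)\ge2\alpha$.

For $y\in\bbZ^d$, let $A_y$ be the event that $\go-z\in A$ for at least $\alpha|\Lambda_{\sqrt n}|$ sites $z\in\ell y+\Lambda_{5\ell}$. These events are increasing. They are independent for sites $y$ at mutual distance at least $15$. By Markov's inequality,
\begin{equation}\label{null}
\bbP(A_y)\le Cn^{23d\theta+\theta-\gep}=Cn^{-(d-1)\theta}\alpha^d.
\end{equation}

On the other hand, let $\Gamma=x+\gamma[r,n-r]$ be a motif, with $\gamma\in\cG$ and $|x-\ell y|\le4\ell$. The proportion of $z\in x+\Lambda_{\sqrt n}$ such that $(\go\cup\Gamma)-z\in A$ has mean at least $2\alpha$. Therefore
\begin{equation}\label{alt}
\bbP(\go\cup\Gamma\in A_y)\ge\alpha.
\end{equation}

\subsection{Coarse graining}

Lemma \ref{pattern}, with $s=\lceil n^{8\theta}\rceil$, shows that a walk of length $L_0=\lceil n^{1+42\theta}\rceil$ has no motif with probability at most $Cn^{-\theta}$. Let $L:=L_0\lceil n^\theta\rceil$. By cutting, a walk of length $L$ has no motif with probability at most $e^{-2n^\theta}$.

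For $\gamma\in\cS_L$, set $\chi(\gamma):=0$ if $\gamma$ contains a motif and $\gamma\subset\Lambda_\ell$. Otherwise set $\chi(\gamma):=\lceil\max_i|\gamma_i|/\ell\rceil\ge1$. Since $\ell/\sqrt L\ge cn^{3\theta/2}$, Lemma \ref{hom}(a) gives
\[
\pi_L\big[\exp(n^\theta\chi)\big]\le2.
\]

Fix $n$ and let $N\to\infty$. Put $k=\lfloor N/L\rfloor$. For $S\sim\pi_N$, let $y_i:=\lfloor S_{iL}/\ell\rfloor$, taken coordinatewise, and let $\chi_i$ be the value of $\chi$ on the piece $S[(i-1)L,iL]$. Let
\[
J:=\{1\le i\le k:\ y_i\notin\{y_0,\dots,y_{i-1}\}\}.
\]
The sites $S_{iL}$ are distinct, so $|J|\ge m_0:=k/(2\ell^d)$.

For $m\ge m_0$ there are at most $(2e\ell^d)^m$ sets of $m$ indices. For each of them, cutting into at most $3m$ pieces shows that the sum of the corresponding $\chi_i$ is at least $m/2$ with probability at most $(2K^3e^{-n^\theta/2})^m$. Hence, if $n$ was chosen large,
\begin{equation}\label{goodspine}
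\sum_{i\in J}\chi_i<|J|/2
\end{equation}
with probability exponentially close to one in $N$.

Suppose that \eqref{goodspine} holds, and let $m=|J|$. Joining $y_i$ to $y_{i-1}$ for each $i\in J$ gives a tree that spans $0$ and $\{y_i\}_{i\in J}$. Its total length is at most $\sum_{i\in J}(1+\chi_i)\le2m$. By going around this tree, we can order any $j$ of its vertices as $z_1,\dots,z_j$ in such a way that
\begin{equation}\label{tour}
\sum_{i=1}^j|z_i-z_{i-1}|\le4m,\qquad z_0:=0.
\end{equation}

At least $m/2$ indices $i\in J$ have $\chi_i=0$. For each of them, $S$ contains a motif to which \eqref{alt} applies with $y=y_i$. Among these sites $y_i$, at least $m/(2\cdot15^d)$ lie in the same class modulo $15$. Given $S$, the corresponding events $\{\go\cup S\in A_{y_i}\}$ are independent. So at least
\[
j(m):=\lceil\alpha m/(4\cdot15^d)\rceil
\]
of them occur, except with probability $e^{-c\alpha m}$.

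Let $\mathcal B_N$ be the following event: for some $m\ge m_0$, there are $j(m)$ sites at mutual distance at least $15$ which satisfy \eqref{tour} and for which all the events $A_{z_i}$ occur. We have just shown that $\bbE[W_N;\mathcal B_N^c]$ is exponentially small in $N$.

The number of sequences satisfying \eqref{tour} with $j=j(m)$ is at most
\[
2^{dj}\binom{4dm+dj}{dj}\le(C/\alpha)^{dj}.
\]
By \eqref{null}, for large $n$ we get $\bbP(\mathcal B_N)\le\sum_{m\ge m_0}2^{-j(m)}$, which is also exponentially small. Thus, for some small $c'>0$,
\[
\bbP(W_N\ge e^{-c'N})\le\bbP(\mathcal B_N)+e^{c'N}\bbE[W_N;\mathcal B_N^c]
\]
is summable in $N$. The Borel--Cantelli lemma gives $\mu_d(p_0)\le e^{-c'}p_0\mu$, a contradiction. \qed

\section{Proof of Proposition \ref{block}}

Let $\delta$ be small; it is fixed at the end. Condition on $O:=(S[0,a],S[a+n,N])$, and let $x=S_{a+n}-S_a$. The block $S[a,a+n]-S_a$ then has law $\pi_n(\,\cdot\mid E_O)$, for some event $E_O\subset\{S_n=x\}$. Call $O$ \emph{typical} if
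\[
|x|\le n^{1/2+\delta}\quad\text{and}\quad\pi_n(E_O)\ge n^{-d/2-(d+1)\delta}.
\]
For each $x$ there are at most $|\cS_a||\cS_{N-a-n}|$ values of $O$, and each has probability $|E_O|/|\cS_N|$. By (A1) and Lemma \ref{hom}(a), $O$ is typical except with probability $Cn^{-\delta}$.

Fix a typical $O$. Cut the block into pieces of lengths $M$, $n':=n-2M$ and $M$. Once the first two are known, the displacement of the third is prescribed. By Lemma \ref{hom}(b), $\max q_M\le Cn^{-d/2+(d-1)\delta}$. So the conditional joint law of the displacement of the first piece and of the shape of the second is at most
\begin{equation}\label{joint}
K^3\,\frac{\max q_M}{\pi_n(E_O)}\;q_M\otimes\pi_{n'}\le Cn^{2d\delta}\,q_M\otimes\pi_{n'}.
\end{equation}

Let $r=\lceil\sqrt{n'}\rceil\le M$, and let $\lambda$ be the conditional law of
\[
S[a+M+r,\,a+n-M-r]-S_a.
\]
This set contains the central part of the block, shifted by $-S_a$. By the spine identity applied to $f(\,\cdot\cup\Gamma)$, it suffices to prove that
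\begin{equation}\label{goal}
\bbE_p|W_\lambda-1|\le Cn^{-\delta/2}.
\end{equation}

We draw two consequences from \eqref{joint}. First, by Lemma \ref{hom}(c), for small $\delta$,
\begin{equation}\label{meet}
\lambda^{\otimes2}(I>0)\le Cn^{4d\delta}M^{-1/4}\le Cn^{-1/5}.
\end{equation}
Second, on $\Lambda_{\sqrt{n'}}$ the law $q_M$ is at most $Cn^{d\delta}$ times the uniform law, and Lemma \ref{hom}(a) controls its mass elsewhere. Thus
\[
\lambda\le Cn^{3d\delta}\nu_{n',1/2}+\lambda'',\qquad|\lambda''|\le\exp(-n^{\delta/3}).
\]
The spine defining $\nu_{n',1/2}$ is a subset of the one defining $\nu_{n',\gep}$. By Proposition \ref{smear}, Lemma \ref{comp} and \eqref{dom}, for each fixed $\gep\in(3d\delta,1/2]$ and all large $n$,
\[
\Delta(n^{2\gep})=D_{p_0}(\lambda,n^{2\gep})+n^{-2\gep}\le Cn^{3d\delta-b\gep}.
\]

Take $\gep_1=4d\delta/b$ and $\gep_2=5\gep_1/b$, with $\delta$ so small that $\gep_2\le1/2$. For $u_i=n^{2\gep_i}$ we get
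\[
\Delta(u_1)+u_1^2\Delta(u_2)\le Cn^{-\delta}.
\]
Both $\gep_i$ are proportional to $\delta$. So there is $C_1$, depending only on $d$ and $p_0/p$, such that $k=C_1\delta\log n$ satisfies $u_1u_2(p_0/p)^{k/2}\le n^{-\delta}$. Lemma \ref{rep}(b),(c) and \eqref{meet} now give
\[
\bQ_{p,\lambda}(I>0)\le Cn^{-\delta}+Cn^{\frac12C_1\delta\log(1/p)-\frac1{10}}.
\]
For $\delta$ small enough this is at most $Cn^{-\delta}$. Lemma \ref{rep}(d) with $E=\emptyset$ yields \eqref{goal}. \qed

\section{Proof of Proposition \ref{nonempty}}

Let $\mathcal N$ be the number of sites other than $0$ visited by both of two independent walks. It is at least their number of common edges. We prove that
\begin{equation}\label{binom}
\sup_N\pi_N^{\otimes2}\left[\binom{\mathcal N}{j}\right]\le C^j\qquad(j\ge1),
\end{equation}
where $C$ depends only on $d$. This gives $\bbE[W_N^2]\le\sum_{j\ge0}C^j(p^{-1}-1)^j$, which is finite for $p$ close to one. Then $\inf_N\bbP(W_N\ge1/2)>0$, so that $W_N\ge1/2$ infinitely often with positive probability. Hence $\mu_d(p)=p\mu$.

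The analogue of \eqref{binom} is false for simple random walks. We must therefore use the fact that different parts of the same walk repel each other.

\subsection{The cost of many strands in a box}

\begin{lemma}\label{strands}
Let $y_1,\dots,y_m$ be distinct sites of a box of side $\ell\ge1$, and suppose that $\ell\le|x_i-y_i|<2\ell$. Consider the $m$-tuples of self-avoiding paths from $x_i$ to $y_i$ whose interiors are pairwise disjoint. Their total weight is at most
\[
\big(C\ell^{2-d}\min(1,\ell^{d-4}/m)\big)^m.
\]
\end{lemma}

\begin{proof}
Let $T:=m\ell^{4-d}\le\ell^4$. By (A2) we may assume that $T$ is large. The \emph{trace} of a path from $x_i$ to $y_i$ is the set of its sites $v$ with $\ell/4\le|v-x_i|\le\ell/2$. Traces are non-empty, and they all lie in a fixed box of side $C\ell$.

Let $\rho_i$ be the image of $w/(C_0\ell^{2-d})$ under the trace map, where $C_0\ge1$ is chosen so that its mass is at most one. Let $\rho:=m^{-1}\sum_i\rho_i$. Since $m^m/m!\le e^m$, it suffices to prove that
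\begin{equation}\label{disj}
\rho^{\otimes m}(\text{the traces are pairwise disjoint})\le(3/T)^m.
\end{equation}

\smallskip
\emph{Traces are rarely small.} Let $n=\lceil T^{-1/8}\ell^2\rceil$. We claim that
\begin{equation}\label{thin}
\rho(|\tau|<n)\le T^{-2}.
\end{equation}
For a path from $x$ to $y$, call $v$ inner if $|v-x|<\ell/4$, and outer if $|v-x|>\ell/2$. If the trace has fewer than $n$ sites, any $3n$ consecutive sites of the path include $n$ inner or $n$ outer ones. So one of the following holds:
\begin{itemize}
\item the path has fewer than $3n$ sites;
\item its first $3n$ sites include $n$ outer ones, or its last $3n$ sites include $n$ inner ones;
\item some $3n+1$ consecutive sites include $n$ inner and $n$ outer ones.
\end{itemize}
We split the path at zero, one or two such sites respectively, and divide by the number $1$, $n$ or $n^2$ of available choices. One of the resulting pieces travels a distance $\ell/4$ in at most $3n$ steps. By (A2), it gains a factor $e^{-c\ell/\sqrt n}$.

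The remaining sums are $g(y-x)\le\ell^{2-d}$, then $g*g(y-x)\le C\ell^{4-d}$, and finally
\[
\sum_{v\text{ inner},\ v'\text{ outer}}g(v-v')\big[g(v-x)g(y-v')+g(v'-x)g(y-v)\big]\le C\ell^{6-d}.
\]
The total weight is thus at most $CT^{1/4}e^{-cT^{1/16}}\ell^{2-d}$, which proves \eqref{thin}.

\smallskip
\emph{Large families contain many intersecting pairs.} By (A2),
\[
\rho(v_1,\dots,v_k\in\tau)\le C_k\ell^{2-d}\sum_\sigma\prod_{i<k}g(v_{\sigma(i+1)}-v_{\sigma(i)}),
\]
where $\sigma$ runs over permutations. We square, sum over the sites, and use $\sum g^2<\infty$. This gives
\[
\int|\tau\cap\tau'|^k\,\mathrm d\rho^{\otimes2}\le C_k\ell^{4-d}.
\]
Let $\cT$ be a family of traces with $a:=\rho(\cT)\ge2T^{-2}$. By \eqref{thin} and Cauchy--Schwarz,
\[
\int_{\cT^2}|\tau\cap\tau'|\,\mathrm d\rho^{\otimes2}\ge c\,\ell^{-d}(an)^2\ge c\,a^2T^{-1/4}\ell^{4-d}.
\]
Taking $k=41$, we see that the pairs with $|\tau\cap\tau'|>T^{1/8}$ contribute at most $CT^{-5}\ell^{4-d}$, which is negligible. So the intersecting pairs in $\cT^2$ have mass at least
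\[
c\,a^2T^{-3/8}\ell^{4-d}\ge a^2\sqrt T/m.
\]
In particular, some $\tau\in\cT$ meets a proportion at least $\sqrt T/m$ of the mass of $\cT$.

\smallskip
\emph{Conclusion.} We use the algorithm of Kleitman and Winston \cite{KW}. Given $m$ disjoint traces, start with the family $\cT$ of all traces. At each stage, pick the $\tau\in\cT$ that meets the largest mass of $\cT$, breaking ties by a fixed order. If $\tau$ is not one of the $m$ traces, delete it from $\cT$. Otherwise select it, and delete every trace that meets it.

Stop after $s=\lfloor m/2\rfloor$ selections. The final family is determined by the set of selected traces, and it contains the other $m-s$ traces. Its mass is at most
\[
\max\big(2T^{-2},(1-\sqrt T/m)^s\big)=2T^{-2}.
\]
The left side of \eqref{disj} is therefore at most $\binom ms(2T^{-2})^{m-s}\le(3/T)^m$.
\end{proof}

\subsection{Summing the diagrams}

A \emph{diagram} is a set of $j$ non-zero sites with two orderings, red and blue. We view it as two directed paths from $0$ through these sites, with $2j$ \emph{lines} in all. A line $e$ with displacement $z$ has \emph{scale} $h(e):=\lfloor\log_2|z|\rfloor$. Let $m(e)$ be the number of lines with the same color and scale as $e$ that end in the same dyadic box of side $2^{h(e)}$.

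We split each walk at the $j$ sites and use (A1) for its last piece. Lemma \ref{strands} then bounds the left side of \eqref{binom} by
\begin{equation}\label{diag}
C^j\sum_{\text{diagrams}}\ \prod_e2^{(2-d)h(e)}\min\big(1,2^{(d-4)h(e)}/m(e)\big).
\end{equation}
We estimate this sum with a tree of scales, as in perturbative renormalization \cite{GN}.

\medskip

Each of the $j+1$ vertices has four \emph{ports}, one incoming and one outgoing for each color. We attach fictitious lines of infinite scale to the two incoming ports of $0$.

A \emph{node} of level $h\ge0$ is a connected component of the graph of lines of scale at most $h$ that contains a line of scale exactly $h$. The vertices are nodes of level $-1$. Ordered by inclusion and level, the nodes form a rooted tree. Its leaves are the vertices, and it has at most $2j$ other nodes.

A node $\fn$ of level $h(\fn)\ge0$ \emph{owns} its lines of scale $h(\fn)$. Their number $v(\fn)$ satisfies $\sum_\fn v(\fn)=2j$. Among them we choose \emph{tree lines} forming a spanning tree of the children of $\fn$. The others are \emph{loop lines}. Together, the tree lines form a spanning tree of the diagram.

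A port at a vertex of $\fn$ is \emph{free} at $\fn$ if it carries a line of scale larger than $h(\fn)$. Let $k(\fn)$ be the number of free incoming ports. Both colors enter $\fn$, so $k(\fn)\ge2$. There are at most $2k(\fn)$ free ports in all.

Call $\fn$ \emph{marginal} if $k(\fn)=2$. The leaves and the top node are marginal. A node with $s\ge2$ children and no loop line has $k(\fn)\ge2s-(s-1)\ge3$. Hence every marginal node other than a leaf owns a loop line.

Suppose that the lines of scale at most $h$ form $n_h$ components. Then $n_h-1$ tree lines have scale larger than $h$. Among the lines of scale larger than $h$, the loop lines therefore outnumber the tree lines by the sum of $k-2$ over these components. Summing over $h\ge0$,
\begin{equation}\label{power}
\sum_{\text{loop lines}}h(e)-\sum_{\text{tree lines}}h(e)=\sum_{\fn\text{ not marginal}}(k(\fn)-2)\,l(\fn),
\end{equation}
where $l(\fn)\ge1$ is the difference between the level of the parent of $\fn$ and that of $\fn$.

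\medskip

A diagram is determined by the following data.
\begin{enumerate}
\item The tree of nodes, as a plane tree. The children of a node are listed in depth-first order along their spanning tree, the ports of each child being explored in a fixed order. We also record:
\begin{itemize}
\item which nodes are marginal and, for each of these, which of its at most four free ports remain free at its parent;
\item for each port, whether it is unused, or carries a fictitious line, a loop line, a tree line to an earlier child, or a tree line to a later child.
\end{itemize}
There are at most $C^j$ possibilities for all this.
\item For each port, the number $t$ of non-marginal nodes $\fn$ such that the port is free both at $\fn$ and at its parent.
\item The levels of the nodes.
\item The displacements of the tree lines.
\item The pairing of the ports that carry loop lines.
\end{enumerate}
Indeed, reading (1) and (2) from the leaves upwards tells us which node owns the line at each port. The depth-first order then determines the pairing of the tree ports. After (3) and (4) we know all the positions and the scale at each port, and hence the numbers $m(e)$.

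We sum in the reverse order. In (5), an outgoing port whose line is owned by a node $\fn$ of level $h$ has at most $v(\fn)$ possible partners. They lie in at most $5^d$ dyadic boxes. The sum over these partners of the corresponding factor in \eqref{diag} is at most
\[
2^{(2-d)h}\min\big(5^d2^{(d-4)h},\,v(\fn)\big)\le C\,4^{-h}\min\big(1,v(\fn)2^{-h}\big),
\]
because $d\ge5$. In (4), each tree line contributes at most $C4^{h(e)}$. By \eqref{power}, we are left with
\[
C^j\prod_{\fn\text{ not marginal}}4^{-(k(\fn)-2)l(\fn)}\prod_{\fn\text{ marginal, not a leaf}}v(\fn)2^{-h(\fn)}.
\]

For $k\ge3$ and $l\ge1$ we have $4^{-(k-2)l}\le2^{-l}\,2^{-2k/6}$. The first product is thus at most $\prod_\fn2^{-l(\fn)}\prod_{\text{ports}}2^{-t/6}$. Also $\prod_\fn v(\fn)\le4^j$. The sum over (3), performed over $h(\fn)$ for marginal nodes and over $l(\fn)$ for the others, costs at most $C^j$. So do the sums over (2) and (1). This proves \eqref{binom}. \qed

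\begin{thebibliography}{99}

\bibitem{BP} N. Berger and Y. Peres, \emph{Detecting the trail of a random walker in a random scenery}, Electron. J. Probab. \textbf{18} (2013).

\bibitem{Bi} M. Birkner, \emph{A condition for weak disorder for directed polymers in random environment}, Electron. Commun. Probab. \textbf{9} (2004), 22--25.

\bibitem{CH} P. Carmona and Y. Hu, \emph{Strong disorder implies strong localization for directed polymers in a random environment}, ALEA \textbf{2} (2006), 217--229.

\bibitem{CS} Y. Chino and A. Sakai, \emph{The quenched critical point for self-avoiding walk on random conductors}, J. Stat. Phys. \textbf{163} (2016), 754--764.

\bibitem{CY} F. Comets and N. Yoshida, \emph{Directed polymers in random environment are diffusive at weak disorder}, Ann. Probab. \textbf{34} (2006), 1746--1770.

\bibitem{GN} G. Gallavotti and F. Nicol\`o, \emph{Renormalization theory in four-dimensional scalar fields (I)}, Comm. Math. Phys. \textbf{100} (1985), 545--590.

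\bibitem{HS} T. Hara and G. Slade, \emph{Self-avoiding walk in five or more dimensions. I. The critical behaviour}, Comm. Math. Phys. \textbf{147} (1992), 101--136.

\bibitem{JL} S. Junk and H. Lacoin, \emph{Strong disorder and very strong disorder are equivalent for directed polymers}, arXiv:2402.02562.

\bibitem{K} H. Kesten, \emph{On the number of self-avoiding walks}, J. Math. Phys. \textbf{4} (1963), 960--969.

\bibitem{KW} D. J. Kleitman and K. J. Winston, \emph{On the number of graphs without 4-cycles}, Discrete Math. \textbf{41} (1982), 167--172.

\bibitem{L1} H. Lacoin, \emph{Non-coincidence of quenched and annealed connective constants on the supercritical planar percolation cluster}, Probab. Theory Related Fields \textbf{159} (2014), 777--808.

\bibitem{L2} H. Lacoin, \emph{Existence of a non-averaging regime for the self-avoiding walk on a high-dimensional infinite percolation cluster}, J. Stat. Phys. \textbf{154} (2014), 1461--1482.

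\bibitem{La} G. F. Lawler, \emph{The infinite self-avoiding walk in high dimensions}, Ann. Probab. \textbf{17} (1989), 1367--1376.

\bibitem{LDM} P. Le Doussal and J. Machta, \emph{Self-avoiding walks in quenched random environments}, J. Stat. Phys. \textbf{64} (1991), 541--578.

\bibitem{Liu} Y. Liu, \emph{A general approach to massive upper bound for two-point function with application to self-avoiding walk torus plateau}, arXiv:2310.17321.

\bibitem{LPP} R. Lyons, R. Pemantle and Y. Peres, \emph{Conceptual proofs of $L\log L$ criteria for mean behavior of branching processes}, Ann. Probab. \textbf{23} (1995), 1125--1138.

\bibitem{Ma} M. Markering, \emph{Two-sided infinite self-avoiding walk in high dimensions}, arXiv:2410.01507.

\bibitem{Sh} A. Shamov, \emph{On Gaussian multiplicative chaos}, J. Funct. Anal. \textbf{270} (2016), 3224--3261.

\end{thebibliography}

\end{document}
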